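\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{A universal modulus for the Brauer--Manin obstruction at primes of good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\def\qed{{\hfill$\square$}}
\def\lra{\longrightarrow}
\def\ov{\overline}
\def\H{{\rm H}}
\def\Br{{\rm Br}}
\def\Pic{{\rm Pic}}
\def\NS{{\rm NS}}
\def\Gal{{\rm Gal}}
\def\Spec{{\rm Spec}}
\def\Hom{{\rm Hom}}
\def\inv{{\rm inv}}
\def\dlog{{\rm dlog}\,}
\def\A{{\mathbb A}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Cp{{{\mathbb C}_p}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\V{{\mathcal V}}
\def\T{{\mathcal T}}
\def\sC{{\mathcal C}}
\def\sF{{\mathcal F}}
\def\sO{{\mathcal O}}
\def\p{{\mathfrak p}}
\def\f{{\mathfrak f}}
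\def\Op{{\widehat{\mathcal O}^+}}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $X$ be a smooth proper variety over a number field $k$ whose geometric Picard group is torsion-free. With no assumption on the transcendental Brauer group, we prove that the Brauer--Manin set of $X$ is open, and that at the primes of good reduction it is defined by congruences modulo an explicit ideal depending only on $k$. The primes dividing this ideal are the ramified primes and the primes above $2$. Each of them enters the obstruction on some surface with good reduction at that prime. The ideal is best possible for every cyclotomic field. For $\Q$ it is generated by $8$.
\end{abstract}

\centerline{AMS Subject Classification: 14F22, 14G12, 14G20, 11G25}

\section*{Introduction}

Let $k$ be a number field with ring of integers $\sO$, different $\mathfrak d$ and absolute Galois group $\Gamma=\Gal(\ov k/k)$. For a variety $X$ over $k$ put $\ov X=X\times_k\ov k$, and let $\Br_1(X)$ be the kernel of $\Br(X)\to\Br(\ov X)$. The group $\Br(X)/\Br_1(X)$ is the {\it transcendental} Brauer group, and $X(\A_k)^\Br$ is the Brauer--Manin set. The letter $S$ always stands for a finite set of places that includes the archimedean ones, and $\sO_S$ for the ring of $S$-integers.

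This note is about a question of Swinnerton-Dyer, recorded in \cite{CTS}.

\bigskip

\noindent{\bf Question 1}. Suppose that $X$ is the generic fibre of a smooth projective $\sO_S$-scheme with geometrically integral fibres, and that $\Pic(\ov X)$ is torsion-free. Is $X(\A_k)^\Br$ of the form $Z\times\prod_{v\notin S}X(k_v)$, with $Z$ open and closed in $\prod_{v\in S}X(k_v)$?

\bigskip

Colliot-Th\'el\`ene and Skorobogatov \cite[Thm.~3.1]{CTS} proved that it is, provided that $\Br(X)/\Br_1(X)$ is finite of order invertible in $\sO_S$. Finiteness of this group is an open problem in general. Bright and Newton \cite[Thm.~C]{BN} showed that the answer can become negative after a finite extension of $k$, and their result was extended in \cite{ANP}. Pagano \cite{P1,P2} gave counterexamples among K3 surfaces, one of them over $\Q$ at the prime $2$.

For a finite place $v$, with prime ideal $\p_v$ and residue characteristic $p$, write $e_v=v(p)$ and $\delta_v=v(\mathfrak d)$. The strongest general positive result is \cite[Thm.~D]{BN}: if $\Pic(\ov X)$ is torsion-free, $X$ has good reduction at $v$, $e_v<p-1$, and the closed fibre has no non-zero $1$-form, then every element of $\Br(X)$ is constant on $X(k_v)$. By a remark of J.~Newton \cite[Remark~1.6]{BN}, the last two conditions hold when $v\nmid 2\mathfrak d$. This theorem does not give the openness of $Z$, and it does not describe what happens at the remaining primes of good reduction.

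We settle both points. Define
$$
r_v=2\delta_v+\Big\lfloor\frac{e_v}{p-1}\Big\rfloor+\Big\lceil\frac{2e_v}{p-1}\Big\rceil,
\qquad
\f_k=\prod_{v\mid 2\mathfrak d}\p_v^{\,r_v}.
$$
Theorem \ref{main} states that, under the hypotheses of Question 1 alone, $X(\A_k)^\Br$ is open and closed, and that the components outside $S$ of an adelic point matter only through their reductions modulo $\f_k$. In particular, Question 1 has a positive answer as soon as $S$ contains the divisors of $2\mathfrak d$. The ideal $\f_k$ depends neither on the variety nor on the Brauer class. A modulus that grows with the order of the class was obtained by Ieronymou \cite[Prop.~17]{Ie}.

Theorem \ref{sharp} is the converse. For every number field $k$ and every $v\mid2\mathfrak d$ it gives a surface over $k$ itself, with torsion-free geometric Picard group and good reduction at $v$, on which $v$ enters the obstruction. This includes the range $2\le e_v<p-1$, so the hypothesis on $1$-forms in \cite[Thm.~D]{BN} cannot be removed. The same theorem shows that for a cyclotomic field no exponent in $\f_k$ can be lowered. For example, over $\Q$ the exact modulus is $8$. For other fields we do not claim that the exponents are the least possible.

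The proof of Theorem \ref{main} combines Kato's complex, already used in \cite{CTS}, with Kurihara's exponential. Leal \cite{Le} and Kato, Leal and Saito \cite{KLS} used such exponentials to study Swan conductors. We are guided by Bloch's idea \cite{Bl} that $\H^d(\Omega^{d-1})$ is the tangent space to the Chow group of zero-cycles in dimension $d$. The surfaces of Theorem \ref{sharp} are Godeaux--Serre surfaces for non-commutative finite flat group schemes.

\section{Preliminaries}

We first state three known results. Fix an integer $n\geq1$.

\medskip

\noindent{\bf Kato's complex} \cite[\S1, Prop.~1.7]{Ka}. Let $\X$ be a proper scheme over the ring of integers of a $p$-adic field, and let $\X_{(j)}$ be the set of points whose closure has dimension $j$. For $z\in\X_{(j)}$ put $C(z)=\H^{j+1}(\kappa(z),\Z/n(j))$. In characteristic $p$ the $p$-primary part is defined by logarithmic de Rham--Witt sheaves. There is a complex
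\begin{equation}\label{kato}
\cdots\lra\bigoplus_{z\in\X_{(2)}}C(z)\lra\bigoplus_{z\in\X_{(1)}}C(z)\lra\bigoplus_{z\in\X_{(0)}}C(z).
\end{equation}
Up to sign conventions, its components $\partial_z:C(y)\to C(z)$ have the following properties.

(K1) The map $\partial_z$ is zero unless $z$ lies in the closure of $y$. If the local ring of this closure at $z$ is a discrete valuation ring, then $\partial_z$ factors through the cohomology of the completion of $\kappa(y)$. If moreover $\kappa(z)$ has characteristic $0$, it is the usual residue.

(K2) For a closed point $z$ we have $C(z)=\Z/n$. For $y\in\X_{(1)}$ we have $C(y)=\Br(\kappa(y))[n]$, and $\partial_z$ is the sum of the local invariants at the places of $\kappa(y)$ centred at $z$. Hence, by global reciprocity, $\sum_z\partial_z=0$ on $C(y)$ when $y$ lies in the closed fibre.

\medskip

\noindent{\bf Kurihara's exponential} \cite[Thm.~0.1]{Ku1}, \cite[\S9.1]{Ku2}. Let $L$ be a complete discretely valued field of mixed characteristic $(0,p)$, with arbitrary residue field. Let $\eta\in L$ satisfy $v_L(\eta)\geq 2v_L(p)/(p-1)$. For every $d\geq 1$ there is a homomorphism
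$$\exp_\eta:\Omega^{d-1}_{\sO_L/\Z}/n\lra K^M_d(L)/n$$
such that, for $b\in\sO_L$ and $u_2,\dots,u_d\in\sO_L^*$,
\begin{equation}\label{exp}
\exp_\eta(b\,\dlog u_2\wedge\dots\wedge\dlog u_d)=\{\exp(\eta b),u_2,\dots,u_d\}.
\end{equation}
Kurihara treats the $p$-adic completions. The prime-to-$p$ part of the statement is trivial, since principal units are divisible by all integers prime to $p$.

\medskip

\noindent{\bf Breuil--Kisin modules} \cite[Thm.~2.3.5]{Ki1}, \cite[Prop.~1.1.13]{Ki2}, and \cite{Kim,Lau,Liu} for $p=2$. Let $K$ be a $p$-adic field with ring of integers $R$, uniformiser $\pi$, residue field $\F$ and ramification index $e$. Let $K_\infty$ be obtained by adjoining a compatible system of $p$-power roots of $\pi$. The absolute Galois groups of $K_\infty$ and $\F((t))$ are identified, compatibly with inertia. Consider finite free $\F[[t]]$-modules $\mathfrak M$ with a Frobenius-semilinear endomorphism $\varphi$ whose linearisation has cokernel killed by $t^e$. There is an exact anti-equivalence $\mathfrak M\mapsto G(\mathfrak M)$ from this category to that of finite flat commutative $R$-group schemes killed by $p$, and
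$$G(\mathfrak M)(\ov K)\cong\Hom_{\F[[t]],\varphi}(\mathfrak M,\F((t))^{\rm sep})$$
as $\Gal(\ov K/K_\infty)$-modules.

\medskip

We also need the Godeaux--Serre construction for finite flat group schemes (see \cite{Ra} and \cite[\S2]{BMS}), with two prescribed points.

\begin{lem}\label{GS}
Let $O$ be the localisation of $\sO$ at a maximal ideal, with uniformiser $\pi$. Let $H$ be a finite flat group scheme over $O$, and let $\T$ be a non-trivial $H$-torsor over $O$ which has a point modulo $\pi^j$, where $j\geq1$. Then there exist a smooth projective $O$-scheme $\X$ whose fibres are geometrically integral surfaces, an $H$-torsor $\Y\to\X$, and points $P,Q\in\X(O)$, such that

{\rm (i)} $\Y_{\ov k}$ is connected and simply connected;

{\rm (ii)} $P\equiv Q\bmod\pi^j$, the torsor $\Y_P$ is trivial, and $\Y_Q\cong\T$.
\end{lem}
{\it Proof} Let $W$ be the direct sum of the trivial and the regular representations of $H$, and let $w$ be its rank. Let $\P$ be the space of lines in $\Hom(O^{w+2},W)$, and let $D$ be its relative dimension. The surjective maps form an open set $\P^\circ\subset\P$ whose complement has codimension $3$ in each fibre. A point of $H$ that fixes a point of $\P^\circ$ acts on $W$ by a scalar, and the trivial summand forces this scalar to be $1$. So $H$ acts freely on $\P^\circ$. The quotient $\V=\P/H$ is projective and $\P\to\V$ is finite. Over the open subset $\V^\circ=\P^\circ/H$ this map is an $H$-torsor, so $\V^\circ$ is smooth over $O$.

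Let ${}^\T W$ be the twist of $W$ by $\T$. A surjection $O^{w+2}\to{}^\T W$ defines an equivariant map $\T\to\P^\circ$, hence a point $Q\in\V^\circ(O)$ with fibre $\T$. In the same way a surjection $O^{w+2}\to W$ defines a point $P$ with trivial fibre. A point of $\T$ modulo $\pi^j$ identifies ${}^\T W/\pi^j$ with $W/\pi^j$. By Nakayama's lemma we can choose the two surjections to agree modulo $\pi^j$, and then $P\equiv Q\bmod\pi^j$. As $\T$ is non-trivial, $P\neq Q$. So $\mathcal E=P\cup Q$ is flat of degree $2$ over $O$, and its fibre over the residue field $\F$ is a point with a tangent direction.

Embed $\V$ in a projective space. We construct inductively, for $i\le D-2$, an intersection $\V_i$ of $\V$ with $i$ hypersurfaces containing $\mathcal E$, such that $\V_{i,\F}\cap\V^\circ$ is smooth of dimension $D-i$, and $\V_{i,\F}\setminus\V^\circ$ has dimension at most $D-i-3$. Suppose that $\V_i$ is given and $i<D-2$. Poonen's Bertini theorem with Taylor conditions \cite[Thm.~1.2]{Po} provides forms over $\F$, of arbitrarily large degree, which vanish on $\mathcal E_\F$, cut $\V_{i,\F}\cap\V^\circ$ transversally, and are non-zero at a chosen point of each component of $\V_{i,\F}\setminus\V^\circ$. By the flatness of $\mathcal E$ and Serre vanishing, such a form of large degree lifts to a form over $O$ vanishing on $\mathcal E$. This gives $\V_{i+1}$.

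Put $\X=\V_{D-2}$. Along its closed fibre it lies in $\V^\circ$ and is smooth over $O$ of relative dimension $2$. By properness this holds everywhere. The inverse image $\Y\subset\P$ of $\X$ is a complete intersection of relative dimension $2$, so its fibres are geometrically connected. Its generic fibre is \'etale over $\X_k$, hence smooth, and is geometrically simply connected by the Lefschetz theorem. \qed

\section{Evaluation of Brauer classes over a local field}

The notation in this section is as follows:

\medskip

$K$ is a $p$-adic field, with normalised valuation $v_K$,

$R$ is its ring of integers, $\pi$ a uniformiser, $\F$ the residue field,

$e=v_K(p)$, and $\delta$ is the valuation of the different of $K/\Q_p$,

$c=\lceil 2e/(p-1)\rceil$, \ $\tau=\delta+\lfloor e/(p-1)\rfloor$, \ $r=\delta+\tau+c$,

$X$ is a smooth, proper, geometrically integral $K$-variety of dimension $d\geq1$,

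$\X$ is a normal, proper, flat $R$-model of $X$, with closed fibre $Y$.

\medskip

\noindent Our first statement does not require good reduction. Note that the differentials in it are taken over $\Z_p$, not over $R$.

\begin{prop}\label{key}
Suppose that $\pi^m$ kills $\H^d(\X,\Omega^{d-1}_{\X/\Z_p})$. Let $P,Q\in\X(R)$ be congruent modulo $\pi^{m+c}$, and assume that $\X$ is smooth over $R$ at their common reduction. Then $A(P)=A(Q)$ for every $A\in\Br(X)$.
\end{prop}
{\it Proof} Choose $n$ with $nA=0$, and lift $A$ to $a\in\H^2(X,\mu_n)$. Put $\eta=\pi^c$. We view $\sF=\Omega^{d-1}_{\X/\Z_p}/n$ as a Zariski sheaf on $Y$. Coherent sheaves on $\X$ have no cohomology in degree $d+1$, so $\H^d(Y,\sF)$ is a quotient of $\H^d(\X,\Omega^{d-1}_{\X/\Z_p})$ and is killed by $\pi^m$. Kato's complex for $Y$ is the complex of global sections of a complex of flasque Zariski sheaves
$$\sC^0\lra\cdots\lra\sC^d,\qquad \sC^i=\bigoplus_{z\in Y_{(d-i)}}i_{z*}C(z).$$

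{\it Step 1: a map $\sF\to\sC^\bullet$.} For a generic point $y$ of $Y$, let $L_y$ be the completion of $K(X)$ at $y$. Then $\sF_y=\Omega^{d-1}_{\sO_{L_y}/\Z}/n$. Using the Galois symbol and (K1), define
$$\Phi_y:\sF_y\lra C(y),\qquad \omega\mapsto\partial_y(a\cup\exp_\eta(\omega)).$$
These maps give a map of abelian sheaves $\Phi:\sF\to\sC^0$. We claim that its composition with $\sC^0\to\sC^1$ is zero.

Let $z\in Y_{(d-1)}$. Every element of a local ring is a sum of units, so the group $\sF_z$ is generated by the forms
$$\omega=b\,\dlog u_2\wedge\dots\wedge\dlog u_d,\qquad b\in\sO_{\X,z},\quad u_i\in\sO_{\X,z}^*.$$
Let $u_1\in1+\pi\sO_{\X,z}$ be a partial sum of the series $\exp(\eta b)$. We take it so long that $u_1/\exp(\eta b)$ is an $n$-th power in $L_y$ for each generic point $y$ of $Y$ specialising to $z$. For these $y$, formula (\ref{exp}) shows that $\Phi_y(\omega)$ is the residue at $y$ of the single class
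$$a\cup\{u_1,\dots,u_d\}\in\H^{d+2}(K(X),\Z/n(d+1)).$$
This class is defined on $\Spec(\sO_{\X,z}[1/p])$, so it has no residue along the horizontal divisors through $z$. Since (\ref{kato}) is a complex, $\sum_y\partial_z\Phi_y(\omega)=0$. This is the claim.

By (K2), summation over the closed points is well defined on $\H^d(Y,\sC^\bullet)$. We obtain a homomorphism
$$\lambda:\H^d(Y,\sF)\lra\H^d(Y,\sC^\bullet)\lra\Z/n.$$

{\it Step 2: iterated residues.} Let $x_j\in Y_{(j)}$, for $0\le j\le d$, be points such that $x_{j-1}$ is a specialisation of $x_j$. For a bounded complex $\mathcal G$ of abelian sheaves on $Y$ we have the maps
$$\H^0_{x_d}(\mathcal G)\lra\H^1_{x_{d-1}}(\mathcal G)\lra\cdots\lra\H^d_{x_0}(\mathcal G)\lra\H^d(Y,\mathcal G),$$
all functorial in $\mathcal G$. The last one forgets the support, and the others are the boundary maps of local cohomology. For $\mathcal G=\sF$ the composition is an $R$-linear map $\theta:\sF_{x_d}\to\H^d(Y,\sF)$. For $\mathcal G=\sC^\bullet$ we have $\H^{d-j}_{x_j}(\sC^\bullet)=C(x_j)$, and the boundary maps are $\pm\partial_{x_j}$. Thus $\lambda\theta=\pm\partial_{x_0}\cdots\partial_{x_{d-1}}\Phi_{x_d}$. As $\pi^m$ kills the target of $\theta$, we get
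\begin{equation}\label{van}
\partial_{x_0}\cdots\partial_{x_d}(a\cup\exp_\eta(\omega))=0\quad\text{for all }\omega\in\pi^m\sF_{x_d}.
\end{equation}

{\it Step 3: the choice of $\omega$.} We may assume $P\neq Q$. Let $x$ be their reduction, and let $z_1,\dots,z_d$ generate the ideal of $P$ in $\sO_{\X,x}$. All the $z_i(Q)$ lie in $\pi^{m+c}R$. After a substitution in ${\rm GL}_d(R)$, the ideal of $Q$ is $(z_1-t,z_2,\dots,z_d)$ with $0\neq t\in\pi^{m+c}R$. Let $\xi_j$ and $x_j$ be the points given by the prime ideals $(z_{j+1},\dots,z_d)$ and $(\pi,z_{j+1},\dots,z_d)$ respectively. Since $v_K(t)>e/(p-1)$, the element $\log(1-t/z_1)$ lies in $t\sO_{L_{x_d}}$, and its exponential is $1-t/z_1$. So (\ref{van}) applies to
$$\omega=\eta^{-1}\log(1-t/z_1)\,\dlog z_2\wedge\dots\wedge\dlog z_d.$$
It gives $\partial_{x_0}\cdots\partial_{x_d}(a_d)=0$, where for $1\le j\le d$ we write
$$a_j=a\cup\{1-t/z_1,z_2,\dots,z_j\}\in C(\xi_j).$$

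Let $j\geq2$. The local ring of the closure of $\xi_j$ at $x_{j-1}$ is regular with parameters $\pi,z_j$, and $1-t/z_1,z_2,\dots,z_{j-1}$ are units in it. Among its primes of height one, $a_j$ can therefore have a residue only at $x_j$ and at $\xi_{j-1}$. The latter residue is $\pm a_{j-1}$. By (\ref{kato}),
$$\partial_{x_{j-1}}\partial_{x_j}(a_j)=\pm\partial_{x_{j-1}}(a_{j-1}).$$
By descending induction, $\partial_{x_0}\partial_{x_1}(a_1)=0$. On the closure of $\xi_1$, the divisor of $1-t/z_1$ near $x$ is $Q-P$. So the residues of $a_1$ along the horizontal divisors through $x$ are, up to a common sign, $A(Q)$ and $-A(P)$. A last application of (\ref{kato}), together with (K2), gives $\inv A(Q)=\inv A(P)$. \qed

\medskip

Two points of $X(K)$ are called {\it Brauer equivalent} if every element of $\Br(X)$ takes the same value at both.

\begin{cor}\label{finite}
If $\H^1(X,O_X)=0$, then $X(K)$ has only finitely many Brauer equivalence classes, and they are open and closed.
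\end{cor}
{\it Proof} Apply N\'eron smoothening \cite[\S3.1, Thm.~3]{BLR} to a proper model of $X$, and normalise the closure of $X$ in the result. We get a model $\X$ all of whose $R$-points lie in the smooth locus. The $R$-module $\H^d(\X,\Omega^{d-1}_{\X/\Z_p})$ is finitely generated. Its tensor product with $K$ is $\H^d(X,\Omega_{X/K}^{d-1})$. This space is dual to $\H^0(X,\Omega^1_{X/K})$, which is zero by Hodge symmetry. So Proposition \ref{key} applies with some $m$, and each equivalence class is a union of fibres of the map from $X(K)$ to the finite set $\X(R/\pi^{m+c})$. \qed

\medskip

In the case of good reduction we can bound $m$ in terms of $K$ alone. The tool is the integral form of Faltings' extension \cite{Fa}. We obtain it from the cotangent complex, as in \cite[\S8.2]{BMS} and \cite[\S2]{Wa}.

\begin{lem}\label{forms}
Assume that $\X$ is smooth over $R$ and that $\H^1(X_{\ov K},\Z/p)=0$. Then $\pi^\tau$ kills $\H^0(\X,\Omega^1_{\X/R}/p^N)$ for every $N\geq1$.
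\end{lem}
{\it Proof} Let $\mathfrak m$ be the maximal ideal of $\sO_\Cp$, and let
$$\mathfrak a=\{x\in\Cp:\ v_K(x)\geq-\delta-e/(p-1)\}.$$
Let $\Op$ be the completed integral structure sheaf on the pro-\'etale site of the adic space $X_\Cp$, and put $\mathcal M=\mathfrak a\otimes_{\sO_\Cp}\Op/p^N(1)$. By the primitive comparison theorem \cite[Thm.~5.1]{Sc}, the map
$$\H^1(X_\Cp,\Z/p)\otimes\sO_\Cp/p\lra\H^1(X_\Cp,\Op/p)$$
has kernel and cokernel killed by $\mathfrak m$. Since $\mathfrak m^2=\mathfrak m$, our hypothesis and induction on $N$ show that $\mathfrak m$ kills $\H^1(X_\Cp,\mathcal M)$.

The cotangent complex of $\sO_{\ov K}$ over $R$ is the module $\Omega^1_{\sO_{\ov K}/R}$ placed in degree $0$. By Fontaine's theorem \cite[Thm.~1]{Fo} this module is $p$-divisible, and its $p^N$-torsion is $\mathfrak a\otimes\mu_{p^N}$, with $\dlog\zeta$ corresponding to $1\otimes\zeta$. The cotangent complex of a perfectoid $\sO_\Cp$-algebra vanishes modulo $p$ \cite[Lemma~3.14]{BMS}. Affinoid perfectoids form a basis of the site, so the transitivity triangle gives
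$$L_{\Op/R}\otimes^L\Z/p^N\cong\mathcal M[1].$$
For an open set $\mathcal U\subset\X$, let $U\subset X_\Cp$ be the generic fibre of the $p$-adic completion of $\mathcal U_{\sO_\Cp}$. Functoriality of the cotangent complex for the map of ringed sites $(X_\Cp,\Op)\to(\X,\sO_\X)$ yields $\sO_\X(\mathcal U)$-linear maps
$$\gamma:\H^0(\mathcal U,\Omega^1_{\X/R}/p^N)\lra\H^1(U,\mathcal M),$$
compatible with restriction. The map ${\rm dlog}$ from units to the cotangent complex is also functorial, and $(\Op)^*\otimes^L\Z/p^N=\mu_{p^N}[1]$. Hence, for a unit $T$ on $\mathcal U$, the class $\gamma(\dlog T)$ is, up to a universal sign, the image $(T)$ of the Kummer class of $T$ under $\mu_{p^N}\to\mathcal M$.

Now let $\mathcal U=\Spec(B)$ have an \'etale map $(T_1,\dots,T_d):\mathcal U\to{\mathbb G}_m^d$. Write $B'=B\otimes_R\mathfrak a/p^N\mathfrak a$. Then $\mathfrak m$ kills the kernel of
\begin{equation}\label{chart}
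(B')^d\lra\H^1(U,\mathcal M),\qquad(b_i)\mapsto\sum b_i\,(T_i).
\end{equation}
Indeed, adjoining all $p$-power roots of the $T_i$ gives an affinoid perfectoid cover $\widetilde U\to U$ with group $\Delta=\Z_p(1)^d$. By \cite[Lemmas 4.5 and 4.10]{Sc}, the $\Delta$-equivariant map
$$\bigoplus_{\alpha\in(\Z[1/p]\cap[0,1))^d}B'(1)\,T^\alpha\lra\H^0(\widetilde U,\mathcal M)$$
has kernel and cokernel killed by $\mathfrak m$. Inflation is injective on $\H^1$. The summand $\alpha=0$ contributes $\Hom(\Delta,B'(1))$, which the Kummer classes of the $T_i$ identify with $(B')^d$. This proves the assertion on (\ref{chart}).

Let $\omega\in\H^0(\X,\Omega^1_{\X/R}/p^N)$, and write $\omega=\sum b_i\,\dlog T_i$ on $\mathcal U$, with $b_i\in B/p^N$. Since $\mathfrak m$ kills $\gamma(\omega)$, it kills the image of each $b_i$ in $B'$. The $R/p^N$-module $B/p^N$ is flat, hence free. So every coordinate of $b_i$ is represented by an element of $R$ of valuation at least $Ne-\delta-e/(p-1)$. This valuation is an integer, so it is at least $Ne-\tau$. Such open sets $\mathcal U$ cover $Y$, and thus $\pi^\tau\omega=0$. \qed

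\begin{prop}\label{good}
Assume that $\X$ is smooth over $R$ and that $\H^1(X_{\ov K},\Z/p)=0$. Then for every $A\in\Br(X)$ the evaluation map $X(K)\to\Br(K)$ factors through $\X(R/\pi^r)$.
\end{prop}
{\it Proof} Serre duality over $R/p^N$ gives
$$\Hom_R(\H^d(\X,\Omega^{d-1}_{\X/R}),R/p^N)\cong\H^0(\X,\Omega^1_{\X/R}/p^N)$$
for all $N$. By Lemma \ref{forms}, $\pi^\tau$ kills the finitely generated module $\H^d(\X,\Omega^{d-1}_{\X/R})$. The kernel of the surjection $\Omega^{d-1}_{\X/\Z_p}\to\Omega^{d-1}_{\X/R}$ is a quotient of $\Omega^1_{R/\Z_p}\otimes_R\Omega^{d-2}_{\X/\Z_p}$, so it is killed by $\pi^\delta$. We can therefore take $m=\delta+\tau$ in Proposition \ref{key}. \qed

\bigskip

\noindent{\bf Remark} If $\X$ is smooth and $\H^0(Y,\Omega^1_Y)=0$, then $\H^d(\X,\Omega^{d-1}_{\X/R})=0$, and the same proof gives the exponent $\delta+c$ in place of $r$. For a K3 surface over $\Q_2$ this is the modulus $4$, which is the one that appears in \cite{P1}.

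\section{The Brauer--Manin set over a number field}

We can now remove the hypothesis on the transcendental Brauer group from \cite[Thm.~3.1]{CTS}.

\begin{theo}\label{main}
Let $\X$ be a smooth proper $\sO_S$-scheme with geometrically integral fibres and generic fibre $X$. Suppose that $\H^1(X,O_X)=0$ and that $\NS(\ov X)$ is torsion-free. Let $T$ be the set of primes $v\notin S$ that divide $2\mathfrak d$.

{\rm (i)} The set $X(\A_k)^\Br$ is the inverse image of an open and closed set under the natural map
$$X(\A_k)\lra\prod_{v\in S}X(k_v)\times\prod_{v\in T}\X(\sO/\p_v^{\,r_v}).$$
In particular, it is open and closed in $X(\A_k)$.

{\rm (ii)} Statement {\rm (i)} remains true if we remove from $T$ the primes above any $p$ such that $\Br(X)/\Br_1(X)$ has no element of order $p$.

{\rm (iii)} If $S$ contains the primes dividing $2\mathfrak d$, then Question $1$ has a positive answer for $X$.
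\end{theo}
{\it Proof} We may assume $\dim X\geq1$. The hypotheses say that $\Pic(\ov X)$ is torsion-free. By the Kummer sequence $\H^1(\ov X,\Z/\ell)=0$ for every prime $\ell$, and the same then holds over each $\ov{k}_v$. We examine the evaluation of $\Br(X)$ at each place.

Let $v\notin S\cup T$. Then $e_v=1<p-1$ and $\tau=0$. By Lemma \ref{forms} the closed fibre at $v$ has no non-zero $1$-form. By the theorem of Bright and Newton stated in the introduction, all evaluation maps at $v$ are constant.

For $v\in T$, all evaluation maps factor through $\X(\sO/\p_v^{r_v})$ by Proposition \ref{good}.

For $v\in S$, there is a finite partition of $X(k_v)$ into open and closed sets on which all evaluation maps are constant. This is Corollary \ref{finite} if $v$ is finite. If $v$ is archimedean we take the connected components.

Thus membership in $X(\A_k)^\Br$ depends only on the pieces that contain the components at $S$, and on the reductions of the components at $T$. This proves (i) and (iii).

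Under the assumption of (ii), the $p$-primary part of $\Br(X)$ lies in $\Br_1(X)$. At a prime of good reduction above $p$, and under our geometric hypotheses, algebraic classes and classes of order prime to $p$ have constant evaluation \cite[Prop.~2.3 and 2.4]{CTS}. This proves (ii). \qed

\medskip

The theorem of Colliot-Th\'el\`ene and Skorobogatov is contained in (ii). For $k=\Q$ we have $r_2=3$, which gives the following statement.

\begin{cor}
In the situation of Theorem $\ref{main}$, let $k=\Q$. If $2\in S$, then Question $1$ has a positive answer. If $2\notin S$, then whether an adelic point $(P_v)$ lies in $X(\A_\Q)^\Br$ depends only on the $P_v$ with $v\in S$ and on $P_2$ modulo $8$.
\end{cor}

\begin{cor}
In the situation of Theorem $\ref{main}$ the following hold.

{\rm (i)} The set $X(\A_k)^\Br$ is cut out by finitely many elements of $\Br(X)$.

{\rm (ii)} There is an integer $N\geq1$, depending only on $k$, such that $NA$ is constant on $X(k_v)$ for all $A\in\Br(X)$ and all $v\notin S$. For $k=\Q$ one can take $N=4$.
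\end{cor}
{\it Proof} (i) The complement of $X(\A_k)^\Br$ is compact. It is covered by the open sets of points that are not orthogonal to a given class.

(ii) Only the primes $v\in T$ matter. Let $Y$ be the closed fibre at $v$, let $\F$ be the residue field, and let ${\rm fil}_j$ be Kato's filtration on $\Br(X_{k_v})$. By \cite[Thm.~A and Remark~1.1]{BN}, a class whose evaluation over all finite unramified extensions depends only on reduction modulo $\p_v^j$ lies in ${\rm fil}_j$. It even lies in ${\rm fil}_{j-1}$ if $p\nmid j$. So Proposition \ref{good} gives $\Br(X_{k_v})={\rm fil}_{r_v}$, and $\Br(X_{\Q_2})={\rm fil}_2$ when $k=\Q$.

For $j\geq1$ the refined Swan conductor embeds ${\rm fil}_j/{\rm fil}_{j-1}$ in an $\F_p$-vector space. Hence $p^{r_v}A\in{\rm fil}_0$, and $4A\in{\rm fil}_0$ when $k=\Q$. By \cite[Thm.~A]{BN}, a class in ${\rm fil}_0$ has constant evaluation if its residue in $\H^1(Y,\Q/\Z)$ comes from $\H^1(\F,\Q/\Z)$. This is automatic here, because $\pi_1(Y_{\ov\F})$ is a quotient of $\pi_1(\ov X)$, whose abelianisation is trivial. \qed

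\section{Ramified primes, the prime 2, and finite flat group schemes}

In this section $v$ is a finite place of $k$ above $p$, and $O$ is the localisation of $\sO$ at $\p_v$, with uniformiser $\pi$. We use the notation $R,e,\delta,r$ of Section 2 for the field $K=k_v$.

\begin{theo}\label{sharp}
Suppose that $v$ divides $2\mathfrak d$.

{\rm (i)} There exist a smooth projective $O$-scheme $\X$ whose fibres are geometrically integral surfaces, points $P,Q\in\X(O)$, and a class $A\in\Br(X)$ on the generic fibre $X$, such that $\Pic(\ov X)$ is torsion-free and
$$\inv_vA(P)\neq\inv_vA(Q).$$

{\rm (ii)} Suppose that, for some $s\geq1$, the field $k$ contains the $p^s$-th roots of unity and $e_v=(p-1)p^{s-1}$. Then one can also arrange that $P\equiv Q\bmod\p_v^{\,r_v-1}$.
\end{theo}

The rational point $P$ lies in $X(\A_k)^\Br$, whereas the adelic point obtained by replacing its $v$-component with $Q$ does not. Spreading out $\X$, we get a negative answer to Question 1 caused by the prime $v\notin S$. If $k$ is a cyclotomic field, $\Q$ included, then (ii) applies to every $v\mid2\mathfrak d$.

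\medskip

We begin with a variant of the action of the symplectic group on a Heisenberg group, a construction that goes back to Weil \cite{We}. A map of abelian groups $f:G\to M$ is called {\it quadratic} if $f(mx)=m^2f(x)$ for all $m\in\Z$, and its polar form $b(x,y)=f(x+y)-f(x)-f(y)$ is biadditive. Suppose that $n$ kills $G$ and $M$. Let $V=(\Z/n)^6$, with basis $e_1,\dots,e_6$ and bilinear form
$$\beta(y,y')=y_1y'_4+y_2y'_5+y_3y'_6.$$
Let $N$ be the group $(V\otimes G)\times M$ with the law
$$(x,z)(x',z')=(x+x',\,z+z'+(\beta\otimes b)(x,x')).$$
For a symmetric bilinear form $\phi$ on $V$ and $x=\sum e_i\otimes x_i$, put
$$(\phi\otimes f)(x)=\sum_i\phi(e_i,e_i)f(x_i)+\sum_{i<j}\phi(e_i,e_j)b(x_i,x_j).$$
This is the unique quadratic map with polar form $\phi\otimes b$ that sends $y\otimes g$ to $\phi(y,y)f(g)$. In particular, it does not depend on the basis.

Let $\Sigma={\rm Sp}_6(\Z/n)$ be the group of automorphisms of the alternating form $\beta-{}^t\beta$. For $\sigma\in\Sigma$ the form $\phi_\sigma=\sigma^*\beta-\beta$ is symmetric. Define
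$$\sigma(x,z)=(\sigma x,\,z+(\phi_\sigma\otimes f)(x)).$$
The formula for the polar form shows that this is an automorphism of $N$. The identity $\phi_{\sigma\sigma'}=\sigma'^*\phi_\sigma+\phi_{\sigma'}$ shows that we get an action of $\Sigma$. We set
$$H(f)=N\rtimes\Sigma.$$
This group is functorial in $(G,M,f)$, and $M$ is a central subgroup of it.

\begin{lem}\label{perfect}
If the values of $f$ generate $M$, then $H(f)$ is a perfect group.
\end{lem}
{\it Proof} The group $\Sigma$ is perfect, being a quotient of the perfect group ${\rm Sp}_6(\Z)$. Fix $g\in G$, and for $y\in V$ put $[y]=(y\otimes g,\beta(y,y)f(g))\in N$. Then $\sigma[y]=[\sigma y]$. As ${\rm Sp}_6(\Z)$ is transitive on primitive vectors, the elements $[e_i]$, $[e_1+e_2]$ and $[e_1+e_4]$ all have the same image in the abelianisation of $H(f)$. This image is trivial because $[e_1][e_2]=[e_1+e_2]$. Next,
$$[e_1+e_4]=[e_4]\,[e_1]\,(0,f(g)),$$
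so $(0,f(g))$ has trivial image too. As $g$ varies, these elements generate $N$. \qed

\medskip

For a character $\chi:\Gamma\to\Z/n$, let $E_\chi$ be the group $\mu_n\times\mu_n$ with the Galois action
$$g(w,z)=(g(w)\,g(z)^{\chi(g)},\,g(z)).$$
It is an extension of $\mu_n$ by $\mu_n$. Its boundary map $k^*/k^{*n}\to\Br(k)[n]$ sends $u$ to $\pm\chi\cup u$.

\begin{prop}\label{constr}
Let $G$ and $M=\mu_n\times M'$ be finite flat commutative $O$-group schemes killed by $n$. Let $f:G\to M$ be a morphism of $O$-schemes, and let $\chi:\Gamma\to\Z/n$ be a character. Assume the following.

{\rm (a)} On $\ov k$-points $f$ is quadratic, and its values generate $M(\ov k)$.

{\rm (b)} There is an extension of $\Gamma$-modules $0\to\mu_n\to\widetilde M\to M(\ov k)\to0$, killed by $n$, whose restriction to the factor $\mu_n$ of $M$ is $E_\chi$. The map $f$ lifts to a $\Gamma$-equivariant quadratic map $\tilde f:G(\ov k)\to\widetilde M$.

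{\rm (c)} There are $j\geq1$ and $u\in1+\pi^jO$ with $\inv_v(\chi\cup u)\neq0$.

\noindent Then the conclusion of Theorem $\ref{sharp}$ {\rm (i)} holds, with $P\equiv Q\bmod\pi^j$.
\end{prop}
{\it Proof} Identities between morphisms of finite flat $O$-schemes can be checked on $\ov k$-points. So the formulas above define a finite flat $O$-group scheme $H=H(f)$, in which $\Sigma$ is a constant subgroup. By (b) we have a central extension of finite $k$-group schemes
\begin{equation}\label{central}
1\lra\mu_n\lra H(\tilde f)\lra H_k\lra1,
\end{equation}
whose restriction to $\mu_n\subset M_k\subset H_k$ is $E_\chi$.

Let $\T$ be the $H$-torsor induced from the $\mu_n$-torsor $x^n=u$. It has a point modulo $\pi^j$. The boundary map of (\ref{central}) sends $\T_k$ to $\pm\chi\cup u$, so $\T$ is non-trivial. Let $\Y\to\X$, $P$ and $Q$ be given by Lemma \ref{GS}. Then $\pi_1(\ov X)\cong H(\ov k)$, which is perfect by Lemma \ref{perfect}. Hence $\Pic(\ov X)[\ell]=\Hom(\pi_1(\ov X),\mu_\ell)=0$ for every prime $\ell$.

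Let $A$ be the image of the class of $\Y_k$ under the composition
$$\H^1(X,H_k)\lra\H^2(X,\mu_n)\lra\Br(X),$$
where the first arrow is the boundary map of (\ref{central}). By functoriality $A(P)=0$ and $A(Q)=\pm\chi\cup u$. \qed

\bigskip

\noindent{\it Proof of Theorem \ref{sharp} (ii)} Put $q=p^s$ and $n=q^2$. Let $\zeta\in\ov k$ be a primitive $q^3$-th root of unity, and put $\zeta_n=\zeta^q$ and $\zeta_q=\zeta^n\in k$. Write the $p$-adic cyclotomic character of $\Gamma$ as $\varepsilon=1+q\kappa$. Note that $q/2\in\Z_p$ for every $p$. Define
$$\chi=\frac{\varepsilon-\varepsilon^{-1}}{2q}=\varepsilon^{-1}\Big(\kappa+\frac q2\kappa^2\Big)\ \bmod n.$$
This is a character. Indeed, if $\varepsilon$ and $\varepsilon'$ denote the values at $g$ and $g'$, then
$$\chi(gg')-\chi(g)-\chi(g')=\frac{(\varepsilon-1)(\varepsilon'-1)(\varepsilon\varepsilon'-1)}{2q\,\varepsilon\varepsilon'}
=n\cdot\frac{\kappa\kappa'(\kappa+\kappa'+q\kappa\kappa')}{2\,\varepsilon\varepsilon'},$$
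and the last fraction lies in $\Z_p$, also when $p=2$.

Let $G$ be the Kummer extension of $\Z/n$ by $\mu_n$ attached to the unit $\zeta_q$. Its points are the pairs $(x,i)$ with $i\in\Z$ and $x^n=\zeta_q^i$, modulo the subgroup generated by $(\zeta_q,n)$. It is finite and flat over $O$. We identify $G(\ov k)$ with $(\Z/n)^2$ by letting $(i,j)$ correspond to $(\zeta^{i+qj},i)$. The Galois action is then
$$g(i,j)=(i,\,\kappa i+\varepsilon j).$$
The formula $f_1(x,i)=x^{qi}$ defines an $O$-morphism $f_1:G\to\mu_n$. If $p$ is odd, let $M'$ and $f_2:G\to M'$ be trivial. If $p=2$, let $M'=\mu_2$, and define the $O$-morphism $f_2:G\to\mu_2$ to be $1$ for $i$ odd and $x^{n/2}\zeta_q^{-i/2}$ for $i$ even. Finally, define $h:G(\ov k)\to\mu_n$ by the last of the following formulas:
$$f_1(i,j)=\zeta_n^{\,i^2+qij},\qquad f_2(i,j)=(-1)^{ij+j^2}\ \ (p=2),\qquad h(i,j)=\zeta_n^{\,ij+(q/2)j^2}.$$
All three maps are quadratic. The values of $f=(f_1,f_2)$ at $(1,0)$ and $(0,1)$ generate $M(\ov k)$. So condition (a) of Proposition \ref{constr} holds.

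The exponent of $\zeta_n$ in $h(g(i,j))\,h(i,j)^{-\varepsilon}$ is
$$\Big(\kappa+\frac q2\kappa^2\Big)i^2+q\kappa\varepsilon\, ij+\frac n2\kappa\varepsilon\, j^2
=\varepsilon\chi\,(i^2+qij)+\frac n2(\kappa^2ij+\kappa\varepsilon j^2).$$
Modulo $n$ the last term is $0$ if $p$ is odd, and is $\frac n2\kappa(ij+j^2)$ if $p=2$. Therefore
$$h\circ g=h^{\varepsilon}\,f_1^{\,\varepsilon\chi}\,f_2^{\,\kappa}.$$
Let $\widetilde M=\mu_n\times\mu_n\times M'(\ov k)$, with
$$g(w,z,z')=(w^\varepsilon z^{\varepsilon\chi}z'^{\,\kappa},\,z^\varepsilon,\,z').$$
This is an action of $\Gamma$, because $\chi$ is a character, and so is $\kappa\bmod2$ when $p=2$. The map $\tilde f=(h,f_1,f_2)$ is equivariant. This gives (b).

The field $K$ is unramified over $\Q_p(\zeta_q)$, so $\delta=se-e/(p-1)$. Hence $r+\delta=3se$, and the trace from $K$ to $\Q_p$ maps $\pi^{r-1}R$ onto $(q^3/p)\Z_p$. Choose $y\in\pi^{r-1}R$ with trace $q^3/p$. Since $r-1>e/(p-1)$, we can form $u_0=\exp(y)\in1+\pi^{r-1}R$, and its norm is $\exp(q^3/p)$. By local class field theory, the value of $\varepsilon$ on the Artin symbol of $u_0$ is $\exp(\pm q^3/p)$. The corresponding value of $\chi$ is a unit times $q^2/p$, which is non-zero modulo $n$. So $\chi\cup u_0\neq0$ in $\Br(K)$. Any $u\in O$ close enough to $u_0$ satisfies (c) with $j=r-1$. \qed

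\bigskip

\noindent{\it Proof of Theorem \ref{sharp} (i)} If $e=1$, then $p=2$, and (ii) applies with $s=1$. So assume $e\geq2$, and take $n=p$. Consider the module $\mathfrak M=\F[[t]]m_1\oplus\F[[t]]m_2$ with
$$\varphi(m_1)=tm_1,\qquad\varphi(m_2)=tm_2+m_1.$$
The cokernel of the linearisation of $\varphi$ is killed by $t^2$, hence by $t^e$. The module $\mathfrak M$ is an extension of $\F[[t]]m_1$ by itself. So we obtain an exact sequence
$$0\lra G_1\lra G_2\lra G_1\lra0$$
of finite flat $R$-group schemes killed by $p$, with $G_1$ of order $p$. In a suitable basis $\Gal(\ov K/K)$ acts on $G_2(\ov K)$ by
$$\psi\cdot\begin{pmatrix}1&\chi\\0&1\end{pmatrix},$$
where $\psi$ and $\chi$ are characters with values in $\F_p^*$ and $\Z/p$ respectively.

The restriction of this representation to $K_\infty$ is the space of solutions of
$$x_1^p=tx_1,\qquad x_2^p=tx_2+x_1.$$
If $x_1\neq0$, then $z=x_2/x_1$ satisfies $z^p-z=1/t$. So the representation is wildly ramified, and thus $\chi$ is ramified.

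By the Grunwald--Wang theorem, $\psi$ and $\chi$ are restrictions of characters of $\Gamma$ with the same targets, for which we keep the same names. The special case of that theorem does not arise, since for $p=2$ the targets have order at most $2$. The generic fibres of $G_1$ and $G_2$, and the maps between them, are now defined over $k$. Intersecting their affine algebras over $k$ with the given $R$-lattices, we descend $G_1$, $G_2$ and these maps to $O$.

Let $G_1^D$ be the Cartier dual of $G_1$. Put $G=G_2\times G_1^D$ and $M=\mu_p$, and let $f$ be the composition
$$G_2\times G_1^D\lra G_1\times G_1^D\lra\mu_p.$$
It satisfies (a). The module $\widetilde M=G_2(\ov k)\otimes G_1^D(\ov k)$ is the extension $E_\chi$, and $\tilde f(x,y)=x\otimes y$ is an equivariant quadratic lifting of $f$. This gives (b). Finally, a ramified character of order $p$ is non-trivial on $1+\pi R$, and $1+\pi O$ is dense in this group. So (c) holds with $j=1$. \qed

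\bigskip

\noindent{\bf Remarks} 1. Theorems \ref{main} and \ref{sharp} together say that a finite place $v$ of $k$ enters the Brauer--Manin obstruction on some smooth projective $k$-variety with torsion-free geometric Picard group and good reduction at $v$ if and only if $v\mid2\mathfrak d$. The construction gives no control over the reduction of the examples at the other primes.

2. When $2\le e_v<p-1$, the closed fibres of our surfaces must carry non-zero $1$-forms, by \cite[Thm.~D]{BN}.

3. The exponent $r$ in Proposition \ref{good} is the least possible when $K$ is unramified over $\Q_p(\zeta_{p^s})$ for some $s\geq1$. We have not determined the least exponent for other ramified $p$-adic fields.

\end{document}
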